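# Optimal error of differentially private linear queries based on two-level log-concave noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider log-concave measures with a prescribed core and with exponential tails in a prescribed norm, which we call two-level measures. We use them to determine, up to absolute constants, the least error of an $\epsilon$-differentially private mechanism in the model of Hardt and Talwar, for every family of linear queries and every error norm. The answer is an anisotropic Cheeger constant divided by $\epsilon$. The construction also gives pure privacy at the error of the Gaussian mechanism, with $\log(1/\delta)$ replaced by the logarithm of the size of the universe. We then settle orthogonal range counting on $[n]^d$ in every fixed dimension. With $\lambda=\min\{\log(\epsilon/\delta),\log n\}$, the optimal maximal error under $(\epsilon,\delta)$-privacy has order $\epsilon^{-1}\lambda^{1/2}(\log n)^{d+1/2}$, and the optimal root mean square error has order $\epsilon^{-1}\lambda^{1/2}(\log n)^{d}$. In particular, the optimal maximal error under pure privacy has order $\epsilon^{-1}(\log n)^{d+1}$.

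## 1. Introduction

Differential privacy [11] is the standard guarantee for releasing statistics of sensitive data. Many such statistics, including marginal tables, distribution functions and range counts, are linear in the histogram of the data. They are usually released with Gaussian or Laplace noise. Gaussian noise adapts well to the geometry of the queries but gives only approximate privacy. Laplace noise gives pure privacy but can be far less accurate.

We address two questions about this trade-off. What is the least error compatible with pure privacy, for given linear queries and a given norm? And what is the order of the least error for counting points in axis-parallel boxes? In both cases the known upper and lower bounds differ by unbounded factors.

### 1.1. General theory of private linear queries

Let $A$ be an $m\times N$ matrix. A *mechanism* assigns a random vector $\mathcal M(x)\in\mathbb R^m$ to each histogram $x$, measurably in $x$. It is *$(\epsilon,\delta)$-private* if
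$$\mathbb P(\mathcal M(x)\in S)\le e^{\epsilon}\,\mathbb P(\mathcal M(x')\in S)+\delta$$
for all Borel sets $S$ whenever $\|x-x'\|_1\le1$. If $\delta=0$ it is *$\epsilon$-private*. Its *error* in a norm is $\sup_x\mathbb E\|\mathcal M(x)-Ax\|$. Histograms range over $\mathbb N_0^N$ in the *counting model*, and over $\mathbb R^N$ in the *real model* of Hardt and Talwar [15]. Upper bounds in the real model also hold in the counting model.

For pure privacy and Euclidean error, Hardt and Talwar bounded the error below by volumes of projections of $K=AB_1^N$. Assuming the slicing conjecture, they gave a mechanism which is optimal within a factor $O(\log^{3/2}m)$. Bhaskara, Dadush, Krishnaswamy and Talwar [5] removed the assumption and reduced the factor to $O(\log m)$ in root mean square. For approximate privacy, correlated Gaussian noise is nearly optimal [13, 22]. Passing from approximate to pure privacy is shown in [22] to cost at most a factor polylogarithmic in $m$ and $N$.

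### 1.2. Orthogonal range counting

Here $m=N=n^d$ and
$$(A_{n,d}\,x)(w)=\sum_{v\le w}x(v),\qquad w\in[n]^d,$$
with the coordinatewise order. The count in any box is a signed sum of at most $2^d$ such values. The case $d=1$ is known as continual counting [10, 12].

The factorization norm of $A_{n,d}$ has order $(\log n)^d$ [20]. For constant $\epsilon$ and small constant $\delta$, this is the order of the root mean square error [13, 16], and it places the maximal error between $(\log n)^d$ and $(\log n)^{d+1/2}$. Under pure privacy, Laplace noise on a product of binary trees [10] gives maximal error $O((\log n)^{(3d+1)/2})$, and the general mechanisms give exponent $d+O(1)$.

Lower bounds can also be derived from combinatorial discrepancy [21]. The discrepancy of boxes was recently shown to have order $(\log n)^{d-1/2}$ for $d\ge2$ [18, 26, 27], so that route cannot close these gaps.

The case $d=1$ has received recent attention. We recall a preprint of Bairaktari and Larsen [4] proving the lower bound $(\log n)^{3/2}$ for the maximal error under approximate privacy. We have not been able to consult it or any sequels, and we claim no priority for the lower bounds when $d=1$.

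### 1.3. Our contribution

Our starting point is the work of Agapiou, Dashti and Helin [1] on $p$-exponential priors. They show that two spaces take over the role of the Cameron–Martin space. A Hilbert space $\mathcal Q$ describes the admissible shifts, while a Banach space $\mathcal Z$ measures the mass lost under a shift. The bulk of the measure lies near $r^{p/2}B_{\mathcal Q}+rB_{\mathcal Z}$, and the mass near a point is controlled by an infimum over shifts in $\mathcal Z$ [1, Proposition 2.11, Theorem 2.13, Proposition 2.15].

For $p=1$ their shift inequality has the form of pure privacy. We therefore reverse their construction: we prescribe $\mathcal Z$, with unit ball proportional to $K$, and use an infimum over shifts to *define* the noise.

In Section 2 we introduce these measures and show that they are as concentrated as their cores. In Section 3 we determine the optimal error under pure privacy for all queries and norms (Theorem 3.2), and give an explicit bound in terms of factorizations (Corollary 3.4). In Section 4 we prove matching bounds for range counting in the counting model (Theorem 4.1). The lower bound there needs a separate multiscale argument. All proofs are in the supplementary material.

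### 1.4. Notation

We write $[n]=\{1,\dots,n\}$, $|E|$ for volume, and $\operatorname{avg}$ for the uniform average over a finite set. We set $\|z\|_{\rm rms}=(\operatorname{avg}z^2)^{1/2}$. For a symmetric compact convex set $K$, the gauge is $\|\cdot\|_K$, which is infinite off the span of $K$, and the support function is $\phi_K$. The $K$-perimeter of a set $E$ with outer normal $\mathsf n$ is $P_K(E)=\int_{\partial^*E}\phi_K(\mathsf n)$. For a convex body it equals the right derivative of $|E+tK|$ at $t=0$. Constants in $\lesssim$ and $\asymp$ depend only on $d$.

## 2. Two-level measures and their properties

Throughout this section $K\subset\mathbb R^m$ is symmetric, compact and convex, and $\rho_0$ is an upper semicontinuous log-concave probability density.

### 2.1. Two-level measures

**Definition 2.1.** The *two-level measure with core $\rho_0$ and parameters $(K,\epsilon)$* is the probability measure $\mu$ with density proportional to
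$$\rho(z)=\sup_{h}\ \rho_0(z-h)\,e^{-\epsilon\|h\|_K}.$$

For the core $N(0,\sigma^2I)$, the density is proportional to $e^{-\varphi}$, where
$$\varphi(z)=\inf_h\Big\{\frac{\|z-h\|_2^2}{2\sigma^2}+\epsilon\|h\|_K\Big\}.$$
The set $\sqrt{2r}\,\sigma B_2^m+(r/\epsilon)K$ lies between $\{\varphi\le r\}$ and $\{\varphi\le 2r\}$. This is the shape found in [1] for $p=1$, but the two balls can now be chosen separately. Lipschitz envelopes of densities have been used in privacy before, for example in [3, 7]. The issue here is how much mass the envelope adds.

**Proposition 2.2.** *The measure $\mu$ is log-concave, and $\mu(S+h)\le e^{\epsilon\|h\|_K}\mu(S)$ for all Borel $S$ and all $h$ in the span of $K$. In particular, if $AB_1^N\subset K$ and $Z\sim\mu$, then $x\mapsto Ax+Z$ is $\epsilon$-private.*

### 2.2. Growth and concentration

For $t\ge0$ let
$$\rho_t(z)=\max_{h\in tK}\rho_0(z-h),\qquad W(t)=\int\rho_t .$$

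**Proposition 2.3.** *The limit $\iota=\lim_{t\downarrow0}t^{-1}\log W(t)$ exists in $[0,\infty]$, and $W(t)\le e^{\iota t}$ for all $t>0$.*

We call $\iota$ the *growth rate* of the core. For a Gaussian core it is the average, over the noise, of the largest infinitesimal privacy loss. The next theorem shows that control of this average is enough for pure privacy.

**Theorem 2.4.** *Suppose that $\iota\le\epsilon/8$. Let $Z\sim\mu$ and $Z_0\sim\rho_0$. Then, for every seminorm,*
$$(\mathbb E\|Z\|^2)^{1/2}\le15\,\mathbb E\|Z_0\|.$$

We use two kinds of core. For $p\in[1,2]$, let $\xi$ have independent coordinates with density proportional to $e^{-|t|^p/p}$, and put $\xi_j^*=\operatorname{sign}(\xi_j)|\xi_j|^{p-1}$.

**Lemma 2.5.** *The uniform density on a convex body $E$ has $\iota=P_K(E)/|E|$. The density of $\sigma\xi$ has $\iota\le\sigma^{-1}\mathbb E\,\phi_K(\xi^*)$.*

For a Gaussian core, Proposition 2.3 is the McMullen–Vitale bound on the Wills functional; see [25].

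## 3. General error theorem for pure privacy

**Definition 3.1.** For symmetric convex bodies $K,B\subset\mathbb R^m$, the *Cheeger constant of $B$ relative to $K$* is
$$\operatorname{Ch}(K,B)=\inf\Big\{\frac{P_K(E)}{|E|}:\ E\subset B\text{ a convex body}\Big\}.$$

**Theorem 3.2.** *There is an absolute constant $c>0$ with the following property. Let $A$ be an $m\times N$ matrix of rank $m$, let $K=AB_1^N$, and let $\|\cdot\|$ be a norm with unit ball $B$. For $0<\epsilon\le1$, the infimum $\operatorname{opt}_\epsilon$ of the errors of $\epsilon$-private mechanisms in the real model satisfies*
$$c\,\frac{\operatorname{Ch}(K,B)}{\epsilon}\le\operatorname{opt}_\epsilon\le120\,\frac{\operatorname{Ch}(K,B)}{\epsilon}.$$
*The upper bound is given by adding two-level noise whose core is uniform on a convex body.*

The rank assumption is harmless: moving the output to a nearest point in the range of $A$ at most doubles the error. Minkowski's first inequality gives $\operatorname{Ch}(K,B)\ge m(|K|/|B|)^{1/m}$, so the theorem contains the basic volume bound of [15].

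For the lower bound we place a Laplace product prior on the histogram and compare shifted sets, as in the proof of [1, Theorem 3.1]. This yields a set of small perimeter which need not be convex. Convex domains are known to have convex Cheeger sets; see [9, 17] for the anisotropic setting. We prove the form that we need, by a convex envelope argument in the spirit of [2].

**Lemma 3.3.** *Let $K,B$ be symmetric convex bodies. Let $f\ge0$ be Lipschitz, vanish outside $B$, and satisfy $\int\phi_K(\nabla f)<H\int f$. Then some convex body $E\subset2B$ has $P_K(E)\le2H|E|$.*

Cheeger constants can be hard to evaluate. The $p$-exponential cores give explicit mechanisms.

**Corollary 3.4.** *Let $A=UV$ be any factorization, and let $p\in[1,2]$ and $\epsilon>0$. There is an $\epsilon$-private mechanism such that, for every norm and every $x$,*
$$(\mathbb E\|\mathcal M(x)-Ax\|^2)^{1/2}\le\frac{120}{\epsilon}\ \mathbb E\|V^{\mathsf T}\xi^*\|_\infty\ \mathbb E\|U\xi\|.$$
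*In particular, suppose that the rows of $U$ have Euclidean norm at most $\Delta_U$, and the columns of $V$ have Euclidean norm at most $\Delta_V$. Then $p=2$ gives*

- *root mean square error at most $120\,\epsilon^{-1}\Delta_U\Delta_V\sqrt{2\log(2N)}$;*
- *maximal error at most $240\,\epsilon^{-1}\Delta_U\Delta_V\sqrt{\log(2N)\log(2m)}$.*

**Remark 3.5.** These results concern accuracy only. We make no claim about the cost of computing $\operatorname{Ch}(K,B)$ or of sampling the noise exactly. The lower bound in Theorem 3.2 uses the real model, whereas the lower bounds in the next section hold in the counting model.

## 4. The orthogonal range counting setting

### 4.1. Optimal rates

Let $\operatorname{opt}^\infty_{\epsilon,\delta}$ and $\operatorname{opt}^{\rm rms}_{\epsilon,\delta}$ be the infima of the errors, in $\|\cdot\|_\infty$ and $\|\cdot\|_{\rm rms}$, of all $(\epsilon,\delta)$-private mechanisms for $A_{n,d}$ in the counting model.

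**Theorem 4.1.** *There is an absolute constant $n_0$ such that the following holds. Let $d\ge1$, $n\ge n_0$, $0<\epsilon\le1$ and $0\le\delta\le e^{-21}\epsilon$. Put $\lambda=\min\{\log(\epsilon/\delta),\log n\}$, so that $\lambda=\log n$ when $\delta=0$. Then*
$$\operatorname{opt}^\infty_{\epsilon,\delta}\asymp\frac{\sqrt\lambda\,(\log n)^{d+1/2}}{\epsilon},\qquad \operatorname{opt}^{\rm rms}_{\epsilon,\delta}\asymp\frac{\sqrt\lambda\,(\log n)^{d}}{\epsilon}.$$

**Remark 4.2.** Under pure privacy the two exponents are $d+1$ and $d+\frac12$. The tree mechanism with Laplace noise gives $\frac{3d+1}2$ and $\frac{3d}2$, which are larger for every $d\ge2$. The theorem also shows that the two bounds at the end of Corollary 3.4 are attained up to constants. Once $\delta\le\epsilon/n$, approximate privacy offers no gain in order over pure privacy.

**Remark 4.3.** The lower bound uses only histograms with entries below $M=\lceil n/\epsilon\rceil$. For the maximal error it therefore also holds for subsets of $[n]^d$, provided $\epsilon\ge n^{-1/4}$ and $n$ is large. To see this, apply it to the grid of side $\lfloor n^{1/3}\rfloor$, and write each count in unary along a run of $M$ cells in the first coordinate.

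### 4.2. Estimates relating to the lower bound

We will build tests which detect, from the error of an overly accurate mechanism, that one point has been added. This is the general scheme of fingerprinting arguments [8]. The first lemma is the shift inequality which such tests must obey. We write $a_v$ for column $v$ of $A_{n,d}$.

**Lemma 4.4.** *Let $\mathcal M$ be $(\epsilon,\delta)$-private, let $x$ be uniform on $\{0,\dots,M-1\}^{[n]^d}$, and let $Z=\mathcal M(x)-A_{n,d}\,x$. For every $v$ and every measurable $f$ with values in $[0,\Gamma]$,*
$$\mathbb Ef(Z+a_v)\le e^\epsilon\,\mathbb Ef(Z)+(\delta+1/M)\Gamma.$$

We next divide the error among the scales of the first coordinate. Extend $z:[n]\to\mathbb R$ periodically. Let $S_jz(t)$ be either the maximum or the mean of $z$ over $\{t,\dots,t+5^j-1\}$, with the same choice for all $j$. Set
$$D_jz(t)=S_jz(t)-2S_jz(t+2\cdot5^j)+S_jz(t+4\cdot5^j).$$

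**Lemma 4.5.** *The sum $\sum_{j=0}^{L-1}\operatorname{avg}_t|D_jz(t)|$ is at most $8\|z\|_\infty$ if maxima are used, and at most $\sqrt{30L}\,\|z\|_{\rm rms}$ if means are used.*

The telescoping of local maxima in this lemma is related to the oscillation potential used by Wei [26] for discrepancy.

The tests live on a binary tree with leaves $i\in\{-1,1\}^L$. Its internal nodes $I$ are the words of length $|I|<L$. We write $i\in I$ if $I$ is a prefix of $i$. Let $\psi_I(i)=i_{|I|+1}$ for $i\in I$, and $\psi_I(i)=0$ otherwise.

**Definition 4.6.** A *configuration* $\omega$ assigns numbers $g_I\in[-1,1]$ and $b_I\in[0,1]$ to every internal node. We put
$$\bar b(\omega)=L^{-1}\sum_I2^{-|I|}b_I.$$
A configuration $\omega'$ is an *$\eta$-step from $\omega$ towards the leaf $i$* if it agrees with $\omega$ at all $I\not\ni i$, and
$$\eta(1-b_I)\le\psi_I(i)(g_I'-g_I)\le\eta,\qquad|b_I'-b_I|\le4\eta\qquad\text{for all }I\ni i.$$

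Here $g_I$ is a statistic which responds to an added point, and $b_I$ bounds its failure to respond.

**Proposition 4.7.** *There is an absolute constant $L_0$ such that the following holds. Let $L\ge L_0$, $0<\theta\le2^{-9}$ and $0<\tau=\theta\eta L\le12$. Then there are continuous functions $f_i$ of the configuration with*
$$0\le f_i\le2^{-L}e^{20+144\theta^2L},\qquad\sum_if_i\le1,$$
*such that, whenever each $\omega^i$ is an $\eta$-step from $\omega$ towards $i$,*
$$\sum_i\big(f_i(\omega^i)-f_i(\omega)\big)\ge\tau\big(\tfrac12-\bar b(\omega)\big).$$

Finally we place the tree in the grid. Let $5^L\le n/2$ and $u\in[\lfloor n/2\rfloor]$. Give the root the integer interval $[u,u+5^L)$. Give the children $-1$ and $+1$ of each node the second and fourth fifths of its interval, respectively. Let $t_I$ be the left endpoint of the interval of $I$. Each leaf $i$ receives a single point $t_i$.

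For $z:[n]\times[n]^{d-1}\to\mathbb R$ put
$$\zeta_I(y')=\big(D_{L-|I|-1}\,z(\cdot,y')\big)(t_I),\qquad q_u(z)=\frac{\eta}{L(\log n)^{d-1}}\sum_I2^{-|I|}\operatorname{avg}_{y'}|\zeta_I(y')|.$$
Let $Y=[\lfloor n/2\rfloor]^{d-1}$. When $d=1$, both $Y$ and $[n]^{d-1}$ consist of one point, and empty products equal $1$.

**Lemma 4.8.** *Let $0<\eta\le1/2$. For every $u$ and every $y\in Y$ there is a continuous map $z\mapsto\omega_{u,y}(z)$ into configurations such that*

1. *$\omega_{u,y}(z+a_{(t_i,y)})$ is an $\eta$-step from $\omega_{u,y}(z)$ towards $i$, for every leaf $i$;*
2. *$\operatorname{avg}_{y\in Y}\bar b(\omega_{u,y}(z))\lesssim q_u(z)+\sqrt{q_u(z)}$.*

## References

[1] S. Agapiou, M. Dashti and T. Helin. Rates of contraction of posterior distributions based on $p$-exponential priors. *Bernoulli* 27, 2021.

[2] O. Alvarez, J.-M. Lasry and P.-L. Lions. Convex viscosity solutions and state constraints. *J. Math. Pures Appl.* 76, 1997.

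[3] H. Asi and J. Duchi. Instance-optimality in differential privacy via approximate inverse sensitivity mechanisms. *NeurIPS*, 2020.

[4] K. Bairaktari and K. G. Larsen. The binary tree mechanism is optimal for approximate differentially private continual counting. Preprint, 2026 (cited from memory).

[5] A. Bhaskara, D. Dadush, R. Krishnaswamy and K. Talwar. Unconditional differentially private mechanisms for linear queries. *STOC*, 2012.

[6] C. Borell. Convex measures on locally convex spaces. *Ark. Mat.* 12, 1974.

[7] C. Borgs, J. Chayes, A. Smith and I. Zadik. Private algorithms can always be extended. Preprint, 2018.

[8] M. Bun, J. Ullman and S. Vadhan. Fingerprinting codes and the price of approximate differential privacy. *STOC*, 2014.

[9] V. Caselles, A. Chambolle, S. Moll and M. Novaga. A characterization of convex calibrable sets in $\mathbb R^N$ with respect to anisotropic norms. *Ann. Inst. H. Poincaré C* 25, 2008.

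[10] T.-H. H. Chan, E. Shi and D. Song. Private and continual release of statistics. *ACM Trans. Inf. Syst. Secur.* 14, 2011.

[11] C. Dwork, F. McSherry, K. Nissim and A. Smith. Calibrating noise to sensitivity in private data analysis. *TCC*, 2006.

[12] C. Dwork, M. Naor, T. Pitassi and G. Rothblum. Differential privacy under continual observation. *STOC*, 2010.

[13] A. Edmonds, A. Nikolov and J. Ullman. The power of factorization mechanisms in local and central differential privacy. *STOC*, 2020.

[14] H. Fichtenberger, M. Henzinger and J. Upadhyay. Constant matters: fine-grained error bound on differentially private continual observation. *ICML*, 2023.

[15] M. Hardt and K. Talwar. On the geometry of differential privacy. *STOC*, 2010.

[16] M. Henzinger, J. Upadhyay and S. Upadhyay. Almost tight error bounds on differentially private continual counting. *SODA*, 2023.

[17] B. Kawohl and M. Novaga. The $p$-Laplace eigenvalue problem as $p\to1$ and Cheeger sets in a Finsler metric. *J. Convex Anal.* 15, 2008.

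[18] Y. Lei. Tusnády's problem and online two-sample thinning. arXiv:2611.08455, 2026.

[19] F. Maggi. *Sets of Finite Perimeter and Geometric Variational Problems*. Cambridge University Press, 2012.

[20] J. Matoušek, A. Nikolov and K. Talwar. Factorization norms and hereditary discrepancy. *Int. Math. Res. Not.*, 2020.

[21] S. Muthukrishnan and A. Nikolov. Optimal private halfspace counting via discrepancy. *STOC*, 2012.

[22] A. Nikolov, K. Talwar and L. Zhang. The geometry of differential privacy: the sparse and approximate cases. *STOC*, 2013.

[23] A. Prékopa. On logarithmic concave measures and functions. *Acta Sci. Math. (Szeged)* 34, 1973.

[24] R. Schneider. *Convex Bodies: The Brunn–Minkowski Theory*, 2nd ed. Cambridge University Press, 2014.

[25] R. A. Vitale. The Wills functional and Gaussian processes. *Ann. Probab.* 24, 1996.

[26] Z. Wei. Tight bounds for Tusnády's problem in the plane. arXiv:2610.08130, 2026.

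[27] N. Wengiel. Resolving Tusnády's problem. arXiv:2611.06998, 2026.

---

# SUPPLEMENTARY MATERIAL

## A. Proofs of Section 2

**Proof of Proposition 2.2.** The function $\rho_0(z-h)e^{-\epsilon\|h\|_K}$ is log-concave in $(z,h)$, so its supremum over $h$ is log-concave in $z$. It is integrable, because $\rho_0$ decays exponentially and $K$ is bounded. The triangle inequality gives $\rho(z+h)\le e^{\epsilon\|h\|_K}\rho(z)$, and we integrate this over $S$. Finally, $\|x-x'\|_1\le1$ implies $A(x-x')\in K$. ∎

**Proof of Proposition 2.3.** The function $\rho_0(z-h)\mathbf 1\{t\ge0,\ h\in tK\}$ is log-concave in $(t,z,h)$. Hence $\rho_t(z)$ is log-concave in $(t,z)$. Marginals of log-concave functions are log-concave [23], so $\log W$ is concave on $[0,\infty)$. It is also finite, nondecreasing and zero at $0$. Thus $t^{-1}\log W(t)$ is nonnegative and nonincreasing, which proves both claims. ∎

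**Proof of Theorem 2.4.** Since $\rho_t(z)$ is nondecreasing in $t$,
$$\rho(z)=\sup_{t\ge0}e^{-\epsilon t}\rho_t(z)\le\int_0^\infty\epsilon e^{-\epsilon t}\rho_t(z)\,dt.$$
Proposition 2.3 now gives $\int\rho\le\epsilon/(\epsilon-\iota)\le8/7$.

Let $S=\{z:\|z\|\le7\,\mathbb E\|Z_0\|\}$. As $\rho\ge\rho_0$, Markov's inequality yields $\mu(S)\ge\frac78\cdot\frac67=\frac34$.

Borell's lemma [6] states that, for a log-concave probability measure and a symmetric convex set $S$ of measure at least $3/4$, the complement of $tS$ has measure at most $3^{-(t+1)/2}$ for $t\ge1$. Therefore
$$\mathbb E\|Z\|^2\le49\,(\mathbb E\|Z_0\|)^2\Big(1+\int_1^\infty2t\,3^{-(t+1)/2}dt\Big)\le225\,(\mathbb E\|Z_0\|)^2.\qquad∎$$

**Proof of Lemma 2.5.** In the first case $W(t)=|E+tK|/|E|$, and the claim follows by differentiating at $0$.

In the second case write $\rho_0=e^{-\Phi}$. Convexity gives $\rho_0(z-h)\le\rho_0(z)e^{\langle\nabla\Phi(z),h\rangle}$ wherever $\Phi$ is differentiable, and $\nabla\Phi(\sigma\xi)=\xi^*/\sigma$ almost surely. Hence $W(t)\le\mathbb E\exp(t\phi_K(\xi^*)/\sigma)$. Take logarithms, divide by $t$ and let $t\downarrow0$. ∎

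## B. Proofs of Section 3

**Proof of Lemma 3.3.** If $m=1$, then $\int\phi_K(f')\ge P_K(B)\max f\ge P_K(B)|B|^{-1}\int f$, so $E=B$ works.

Let $m\ge2$. The hypothesis is strict, and enlarging $K$ increases $P_K$. We may therefore assume that $\phi=\phi_K$ is smooth off the origin, and that the hypothesis holds with some $H'<H$.

By compactness and lower semicontinuity for sets of finite perimeter [19], the functional $P_K(F)-H'|F|$ has a minimizer $F$ among subsets of $B$. By the coarea formula it is negative on some level set of $f$, so $|F|>0$. Let $\Sigma\subset B$ be the support of Lebesgue measure restricted to $F$. Let $\chi$ be the support function of $\Sigma$. By Alexandrov's theorem, $\chi$ has a second-order expansion at almost every unit vector $\vartheta$. Hessians at $\vartheta$ are regarded below as operators on $\vartheta^\perp$.

*Step 1.* We claim that for each such $\vartheta$ and each $\gamma>0$,
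$$\operatorname{tr}\big(\nabla^2\phi(\vartheta)\,Q^{-1}\big)\le H',\qquad Q=\nabla^2\chi(\vartheta)+\gamma I.\tag{B.1}$$

The point $x_0=\nabla\chi(\vartheta)$ lies in $\Sigma$. Write $x-x_0=a\vartheta+x'$ with $x'\perp\vartheta$, and let $Q_1=Q-\frac\gamma2I$. For $x\in\Sigma$ and small $w\perp\vartheta$, the expansion of $\chi(\vartheta+w)$ gives
$$a+\langle x',w\rangle\le\tfrac12\langle Q_1w,w\rangle.$$
For $x\in\Sigma$ near $x_0$ we may take $w=Q_1^{-1}x'$, and obtain $a+\frac12\langle Q_1^{-1}x',x'\rangle\le0$. Thus
$$q(x)=a+\tfrac12\langle Q^{-1}x',x'\rangle$$
has a strict local maximum on $\Sigma$ at $x_0$, with value $0$.

Near $x_0$ the field $v=(\nabla\phi)(\nabla q)$ is smooth, takes values in $K$, and satisfies $\langle v,\nabla q\rangle=\phi(\nabla q)$. Its divergence at $x_0$ is the left side of (B.1).

Suppose this exceeds $H'$. Choose a small ball $\Omega$ about $x_0$ such that $\operatorname{div}v>H'$ on $\Omega$ and $q<0$ on $(\Sigma\cap\overline\Omega)\setminus\{x_0\}$. For $s<0$ close to $0$, the cap $F_s=F\cap\Omega\cap\{q>s\}$ has positive volume and, up to a null set, is compactly contained in $\Omega$. For almost every such $s$, the divergence theorem gives
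$$H'|F_s|<\int_{F_s}\operatorname{div}v\le\int_{\partial^*F\cap\Omega\cap\{q>s\}}\phi(\mathsf n)-\int_{F\cap\Omega\cap\{q=s\}}\phi\Big(\frac{\nabla q}{\|\nabla q\|_2}\Big)=P_K(F)-P_K(F\setminus F_s).$$
This contradicts the minimality of $F$ and proves (B.1).

*Step 2.* Let $O$ be a random rotation with a smooth density supported near the identity. Set
$$\bar\chi(\vartheta)=\mathbb E\,\chi(O\vartheta)+\gamma\|\vartheta\|_2.$$
This is the support function of a smooth convex body $E$ with positive curvature. We have $E\subset2B$ if $\gamma$ and the support of $O$ are small enough. Fatou's lemma, applied to second differences, gives for unit $\vartheta$
$$\nabla^2\bar\chi(\vartheta)\succeq\mathbb E\big[O^{\mathsf T}(\nabla^2\chi(O\vartheta)+\gamma I)O\big].$$

Matrix inversion is decreasing and convex on positive definite matrices. Hence
$$\kappa(\vartheta):=\operatorname{tr}\big(\nabla^2\phi(\vartheta)\,\nabla^2\bar\chi(\vartheta)^{-1}\big)\le\mathbb E\operatorname{tr}\big(O\nabla^2\phi(\vartheta)O^{\mathsf T}(\nabla^2\chi(O\vartheta)+\gamma I)^{-1}\big).$$
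The inverses have norm at most $1/\gamma$. Also, $O\nabla^2\phi(\vartheta)O^{\mathsf T}-\nabla^2\phi(O\vartheta)\to0$ uniformly in $\vartheta$ as $O\to I$. By (B.1), we can keep $\gamma$ fixed and shrink the support of $O$ until $\kappa\le H$ everywhere.

*Step 3.* Let $x_1\in E$. The symmetry of the mixed volume $V(E,\dots,E,K)=P_K(E)/m$ gives Minkowski's formula [24, Section 5.3]:
$$(m-1)P_K(E)=\int_{\partial E}\kappa(\mathsf n)\,\langle x-x_1,\mathsf n\rangle.$$
The right side is at most $Hm|E|$, and $m/(m-1)\le2$. ∎

**Proof of Theorem 3.2.** *Upper bound.* Let $E\subset B$ be a convex body, and put $s=8P_K(E)/(\epsilon|E|)$. By Lemma 2.5, the uniform density on $sE$ has growth rate $\epsilon/8$. Proposition 2.2 and Theorem 2.4 give an $\epsilon$-private mechanism with error at most $15s$. Now take the infimum over $E$.

*Lower bound.* Let $\mathcal M$ be $\epsilon$-private with error less than $r$. Draw $x$ from the density $\varpi\propto e^{-\epsilon\|x\|_1}$, and let $\mu$ be the law of $\mathcal M(x)-Ax$. For $\|v\|_1\le1$,
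$$\mu(S+Av)\le e^{2\epsilon}\int\mathbb P\big(\mathcal M(x+v)\in S+A(x+v)\big)\,\varpi(x+v)\,dx=e^{2\epsilon}\mu(S).$$

Convolve $\mu$ with a sufficiently narrow Gaussian. The result has a continuous density $\rho$ with $\int\|z\|\rho\le2r$, so $\int_{4rB}\rho\ge1/2$. Let $T=\lceil1/\epsilon\rceil\le2/\epsilon$. Iterating the shift inequality gives
$$\rho(z+h)\ge e^{-4}\rho(z)\qquad\text{for }h\in TK.$$

The sets $D_s=\{\rho>s\}\cap4rB$ therefore satisfy
$$\int_0^\infty|D_s|\,ds\ge\tfrac12,\qquad\int_0^\infty|D_s+TK|\,ds\le\int_0^\infty|\{\rho>e^{-4}s\}|\,ds=e^4.$$
So one of them, say $D$, has positive volume and
$$|D+TK|\le2e^4|D|<110\,|D|.\tag{B.2}$$

If some $h\in TK$ had $\|h\|\ge990r$, the sets $D+jh/110$ with $0\le j\le110$ would be disjoint subsets of $D+TK$. This contradicts (B.2). Hence $D+TK\subset1000rB$.

Let $f(z)=\big(1-T^{-1}\inf_{z'\in D}\|z-z'\|_K\big)_+$. This function equals $1$ on $D$, vanishes outside $D+TK$, and has $\phi_K(\nabla f)\le1/T\le\epsilon$ almost everywhere. By (B.2), $\int\phi_K(\nabla f)<110\,\epsilon\int f$.

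Lemma 3.3 gives a convex body $E\subset2000rB$ with $P_K(E)\le220\,\epsilon|E|$. Rescaling $E$ into $B$ yields $\operatorname{Ch}(K,B)\le440000\,r\epsilon$. ∎

**Proof of Corollary 3.4.** We may assume $V\ne0$. Take $K=VB_1^N$, so that $\phi_K(w)=\|V^{\mathsf T}w\|_\infty$. Let $Z$ be two-level noise whose core is the density of $\sigma\xi$, with $\sigma=8\epsilon^{-1}\mathbb E\,\phi_K(\xi^*)$.

By Proposition 2.2, $Vx+Z$ is $\epsilon$-private, and hence so is $\mathcal M(x)=U(Vx+Z)$. Apply Lemma 2.5 and Theorem 2.4 to the seminorm $\|U\cdot\|$.

For the last claims, use $\mathbb E\|U\xi\|_{\rm rms}\le\Delta_U$. Use also that the expected largest absolute value of $k$ centered Gaussian variables, each of variance at most $\Delta^2$, is at most $\Delta\sqrt{2\log(2k)}$. ∎

## C. Proofs of Section 4

**Proof of Lemma 4.4.** The event $x(v)=0$ contributes at most $\Gamma/M$. Otherwise put $x'=x-e_v$, so that $Z+a_v=\mathcal M(x'+e_v)-A_{n,d}\,x'$. Integrating the privacy inequality over the level sets of $f$ gives, for each fixed $x'$,
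$$\mathbb Ef\big(\mathcal M(x'+e_v)-A_{n,d}\,x'\big)\le e^\epsilon\,\mathbb Ef\big(\mathcal M(x')-A_{n,d}\,x'\big)+\delta\Gamma.$$
The points $x'$ form a subset of the support of $x$, so summing with the uniform weights proves the lemma. ∎

**Proof of Lemma 4.5.** For $0\le r\le4$ let $c_r(t)=S_{j+1}z(t)-S_jz(t+r5^j)$. Then $D_jz=-(c_0-2c_2+c_4)$.

With maxima, $c_r\ge0$ and $\operatorname{avg}c_r=\operatorname{avg}S_{j+1}z-\operatorname{avg}S_jz$. The sum in the lemma is thus at most
$$4(\operatorname{avg}S_Lz-\operatorname{avg}z)\le8\|z\|_\infty.$$

With means, $(D_jz)^2\le6\sum_rc_r^2$, and
$$\operatorname{avg}\sum_rc_r^2=5\big(\|S_jz\|_{\rm rms}^2-\|S_{j+1}z\|_{\rm rms}^2\big).$$
Hence $\sum_j\|D_jz\|_{\rm rms}^2\le30\|z\|_{\rm rms}^2$, and the Cauchy–Schwarz inequality finishes the proof. ∎

**Proof of Proposition 4.7.** For a configuration $\omega$ define the following functions on the leaves:
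$$X(i)=\sum_I\psi_I(i)g_I,\qquad\beta(i)=\frac1L\sum_{I\ni i}b_I,\qquad H=\theta X-8\theta^2L\beta.$$
Let $\nu$ be the probability measure on the leaves proportional to $e^H$. Set
$$f_i=\min\{\nu(i),\Gamma\},\qquad\Gamma=2^{-L}e^{20+144\theta^2L}.$$
These functions have the stated bounds. The penalty in $H$ keeps $\nu$ away from paths on which the statistics do not respond.

*Step 1: the measure $\nu$.* Let $\mathcal E=\sum_i\nu(i)\log(2^L\nu(i))\ge0$. Under the uniform measure, $X$ is a sum of $L$ martingale differences bounded by $1$. Hence $\log\operatorname{avg}e^{2\theta X}\le2\theta^2L$, and the variational formula for entropy gives
$$2\theta\,\mathbb E_\nu X\le\mathcal E+2\theta^2L.$$
Jensen's inequality gives
$$\mathbb E_\nu H-\mathcal E=\log\operatorname{avg}e^H\ge\operatorname{avg}H=-8\theta^2L\,\bar b.$$
Together these show that $\frac12\mathcal E+8\theta^2L\,\mathbb E_\nu\beta\le\theta^2L(1+8\bar b)$. Therefore
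$$\mathbb E_\nu\beta\le\tfrac18+\bar b,\qquad\mathcal E\le18\theta^2L.\tag{C.1}$$

Call $i$ *heavy* if $\nu(i)>e^{-12}\Gamma$, that is, if $\log(2^L\nu(i))>8(1+18\theta^2L)$. Since $t\log t\ge-1$, we have $\mathbb E_\nu(\log(2^L\nu))_+\le\mathcal E+1$. By Markov's inequality, the heavy leaves have $\nu$-mass at most $1/8$.

*Step 2: the effect of a step.* Let $H^i$ and $\nu^i$ correspond to $\omega^i$. By Definition 4.6 and $32\theta\le1/16$,
$$H^i(i)-H(i)\ge\tau(1-\beta(i))-32\theta\tau\ge\tau\big(\tfrac{15}{16}-\beta(i)\big).$$

For any leaf $l$, the change $|H^i(l)-H(l)|$ is at most $2\theta\eta$ times the number of internal nodes containing both $i$ and $l$. Let $J$ be the prefix of $i$ of length $\lfloor L/16\rfloor$. The change is then at most $\tau/8$ for $l\notin J$, and at most $2\tau$ for $l\in J$.

The oscillation of $H$ is at most $3\theta L$, so $\nu(J)\le2^{-|J|}e^{3\theta L}\le2e^{-L/30}$. For $L\ge L_0$ it follows that
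$$\log\mathbb E_\nu e^{H^i-H}\le\frac\tau8+\nu(J)(e^{2\tau}-1)\le\frac\tau8+4\tau e^{24-L/30}\le\frac{3\tau}{16}.$$
Consequently
$$\nu^i(i)\ge\nu(i)e^{w_i},\qquad w_i=\tau\big(\tfrac34-\beta(i)\big)\in[-\tau/4,\,12].$$

*Step 3: summation.* If $i$ is not heavy, then $\nu(i)$ and $\nu(i)e^{w_i}$ are both at most $\Gamma$. Hence
$$f_i(\omega^i)-f_i(\omega)\ge\nu(i)(e^{w_i}-1)\ge\nu(i)w_i.$$
If $i$ is heavy, then $f_i(\omega^i)\ge e^{-\tau/4}f_i(\omega)$. Hence
$$f_i(\omega^i)-f_i(\omega)\ge-\tfrac\tau4\nu(i)\ge\nu(i)(w_i-\tau).$$
Summing over $i$ gives the lower bound $\tau(\frac34-\mathbb E_\nu\beta-\frac18)$. By (C.1), this is at least $\tau(\frac12-\bar b)$. ∎

**Proof of Lemma 4.8.** Adding $a_{(t_i,y)}$ to $z$ adds $\mathbf 1\{t\ge t_i\}\mathbf 1\{y'\ge y\}$ to $z(t,y')$. The statistic $\zeta_I(y')$ uses only the first, third and fifth fifths of the interval of $I$, and none of these contains $t_i$.

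For $y'\ge y$, the three maxima or means therefore change by

- $(0,1,1)$ if $\psi_I(i)=-1$;
- $(0,0,1)$ if $\psi_I(i)=1$;
- $(0,0,0)$ or $(1,1,1)$ if $i\notin I$.

In every case,
$$\zeta_I(y')\ \text{ changes by }\ \psi_I(i)\,\mathbf 1\{y'\ge y\}.\tag{C.2}$$

*The kernel.* For $y\in Y$ and $y'\in[n]^{d-1}$ let
$$T(y,y')=\prod_{k=1}^{d-1}\frac1{y_k'-y_k+\frac12},\qquad\Lambda(y)=\sum_{y'\ge y}T(y,y'),\qquad\Lambda=\min_{y\in Y}\Lambda(y).$$
The sequence $(r+\frac12)^{-1}$, $r\in\mathbb Z$, has a Fourier series of constant modulus $\pi$. So $T$ has $\ell_2$ operator norm at most $\pi^{d-1}$. The entries with $y'\ge y$ are positive. Harmonic sums give
$$\Lambda\ge1,\qquad\Lambda\asymp(\log n)^{d-1},\qquad\sum_{y\in Y:\ y\le y'}T(y,y')\lesssim\Lambda.\tag{C.3}$$

*The configuration.* Let $s=\Lambda/\eta$, so that $1/s\le\eta\le1/2$. Let $\operatorname{cl}(v)=\max\{-1,\min\{1,v\}\}$. Define
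$$G_I=\frac{\Lambda}{\Lambda(y)}\sum_{y'}T(y,y')\operatorname{cl}\Big(\frac{\zeta_I(y')}s\Big),\qquad R_I=\frac2s\sum_{y'\ge y}\frac{T(y,y')}{\Lambda(y)}\,|\zeta_I(y')|.$$
The configuration $\omega_{u,y}(z)$ is given by
$$g_I=\operatorname{cl}(G_I),\qquad b_I=\min\{1,\,2|G_I|+R_I\}.$$

*Property 1.* By (C.2), nodes $I\not\ni i$ are unchanged. Let $I\ni i$. Since $\operatorname{cl}$ is odd, we may assume $\psi_I(i)=1$. For $0\le a\le1/2$ and every real $v$,
$$a(1-2|v|)_+\le\operatorname{cl}(v+a)-\operatorname{cl}(v)\le a.$$

Only terms with $y'\ge y$ change, and there $T$ is positive. Taking $a=1/s$ shows that $G_I$ increases by an amount between $\eta(1-R_I)_+$ and $\eta$. A second application shows that $g_I$ increases by at most $\eta$, and by at least
$$\eta(1-R_I)_+(1-2|G_I|)_+\ge\eta(1-b_I).$$
Finally, $b_I$ changes by at most $2\eta+2/s\le4\eta$.

*Property 2.* Put $\alpha_I=s^{-1}\operatorname{avg}_{y'}|\zeta_I(y')|$. The operator bound on $T$ and $\operatorname{cl}(v)^2\le|v|$ give $\operatorname{avg}_yG_I^2\lesssim\alpha_I$. The last bound in (C.3) gives $\operatorname{avg}_yR_I\lesssim\alpha_I$. Hence
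$$\operatorname{avg}_yb_I\lesssim\alpha_I+\sqrt{\alpha_I}.$$
Now average with the probability weights $2^{-|I|}/L$. The weighted mean of $\alpha_I$ is comparable to $q_u(z)$, so Jensen's inequality gives the claim. ∎

**Proof of Theorem 4.1.** We take $n_0\ge e^{21}$, so that $\lambda\ge21$.

*Upper bounds.* We use the square root factorization, as in [14]. Let $R_0$ be the $n\times n$ lower triangular Toeplitz matrix built from the Taylor coefficients $r_j=4^{-j}\binom{2j}j$ of $(1-t)^{-1/2}$. Then $R_0^2=A_{n,1}$, so $R=R_0^{\otimes d}$ satisfies $R^2=A_{n,d}$. Since $r_j^2\le1/(j+1)$, all rows and columns of $R$ have Euclidean norm at most $\Delta=(1+\log n)^{d/2}$.

If $\lambda=\log n$, both upper bounds follow from Corollary 3.4 with $U=V=R$.

Otherwise $\delta=\epsilon e^{-\lambda}$. Release $R(Rx+\sigma\xi)$, where $\xi$ is standard Gaussian and $\sigma=\Delta\sqrt{8\lambda}/\epsilon$. For neighbouring histograms, the log-likelihood ratio $\ell$ of $Rx+\sigma\xi$ has law $N(a^2/2,a^2)$ with $a\le\epsilon/\sqrt{8\lambda}$. The additive term needed in the privacy inequality is thus at most
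$$\mathbb E(1-e^{\epsilon-\ell})_+\le\mathbb E(\ell-\epsilon)_+\le a\,e^{-\epsilon^2/(8a^2)}\le\delta.$$
The root mean square error is at most $\sigma\Delta$, and the maximal error is at most $\sigma\Delta\sqrt{2\log(2n^d)}$, as required.

*Lower bounds.* Let $\mathcal M$ be $(\epsilon,\delta)$-private. Set
$$L=\lfloor\log_5(n/2)\rfloor,\qquad\theta=2^{-10}\sqrt{\lambda/L},\qquad\eta=\frac{12\epsilon}{\theta L},\qquad M=\lceil n/\epsilon\rceil.$$
For $n_0$ large we have $L\ge L_0$, $\lambda\le2L$, $\theta\le2^{-9}$ and $\eta\le1/2$. Moreover
$$\tau=12\epsilon\le12,\qquad\delta+1/M\le2\epsilon e^{-\lambda},\qquad144\theta^2L\le\lambda/100.$$

Let $Z$ be as in Lemma 4.4, and fix $u$ and $y\in Y$. Apply that lemma to $f_i\circ\omega_{u,y}$ with $v=(t_i,y)$, and sum over the $2^L$ leaves. By Proposition 4.7 and the first part of Lemma 4.8,
$$12\epsilon\Big(\frac12-\mathbb E\,\bar b(\omega_{u,y}(Z))\Big)\le(e^\epsilon-1)+2\epsilon\,e^{20-0.99\lambda}\le3\epsilon.$$
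So $\mathbb E\,\bar b(\omega_{u,y}(Z))\ge1/4$ for all $u$ and $y$. The second part of Lemma 4.8 and Jensen's inequality now give
$$\mathbb E\operatorname{avg}_uq_u(Z)\gtrsim1.\tag{C.4}$$

As $u$ varies, each $t_I$ runs through $\lfloor n/2\rfloor\ge n/3$ distinct points of $[n]$. The weights $2^{-|I|}$ sum to $1$ on each level. Therefore
$$\operatorname{avg}_uq_u(Z)\le\frac{3\eta}{L(\log n)^{d-1}}\operatorname{avg}_{y'}\sum_{j=0}^{L-1}\operatorname{avg}_t\big|D_jZ(\cdot,y')(t)\big|.$$

Combine this with (C.4) and Lemma 4.5, once with maxima and once with means. We obtain
$$\mathbb E\|Z\|_\infty\gtrsim\frac{L(\log n)^{d-1}}\eta,\qquad\mathbb E\|Z\|_{\rm rms}\gtrsim\frac{\sqrt L\,(\log n)^{d-1}}\eta.$$
The errors of $\mathcal M$ are at least these expectations. Since $1/\eta\asymp\sqrt{\lambda L}/\epsilon$ and $L\asymp\log n$, both lower bounds follow. ∎
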